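\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Qcoh}{Qcoh}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
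\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Vv}{\check{V}}
\newcommand{\Yv}{\check{Y}}

\title[Calabi--Yau compactifications of Milnor fibers]{Calabi--Yau compactifications of Milnor fibers via moduli of $A_\infty$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study closed symplectic Calabi--Yau manifolds of complex dimension $d\ge3$ which contain a Milnor fiber, not necessarily as the complement of a divisor. We show that if such a manifold contains the affine hypersurface of degree $d+2$ and has any mirror at all, then its Fukaya category is the derived category of a smooth member of the Dwork family of orbifolds. For a manifold with a mirror, we also show that disjoint Milnor fibers in a class of Brieskorn--Pham singularities have total geometric genus at most one, and that Milnor fibers of multiplicity greater than $d+2$ do not occur. The proofs rest on the fact that an $A_\infty$-structure in the moduli space of Lekili and Ueda can be realized in a geometric Calabi--Yau category only if the corresponding variety has canonical singularities.
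\end{abstract}

\maketitle

\section{Introduction}

\subsection{Milnor fibers in Calabi--Yau manifolds}

The Milnor fiber of the cusp $x^2+y^3$ is a punctured torus. A closed surface with $c_1=0$ has room for one copy of it, but not for two disjoint copies, nor for a Milnor fiber of higher genus. This paper is about the analogs of these facts in higher dimensions.

For a sequence $a=(a_1,\ldots,a_n)$ of integers greater than one, let
\begin{align}
 \Vv_a=\{x\in\bC^n \mid x_1^{a_1}+\cdots+x_n^{a_n}=1\}
\end{align}
be the Brieskorn--Pham Milnor fiber, regarded as a Liouville manifold. Its geometric genus is
\begin{align}
 g(a)=\#\{m\in\bZ_{>0}^n \mid m_1/a_1+\cdots+m_n/a_n<1\}.
\end{align}
If several of these singularities appear in an algebraic degeneration of Calabi--Yau manifolds, then Hodge theory bounds the sum of their genera by $h^{n-1,0}=1$. A symplectic embedding of $\Vv_a$ need not come from a degeneration, and one may ask how much of this rigidity survives. In real dimension four, the Betti numbers of a symplectic manifold with $c_1=0$ are bounded by gauge theory \cite{Ba,Li}. There is no such bound in real dimension six \cite{FP}.

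Two cases with $g(a)=1$ will play a special role:
\begin{align}\label{eq:two}
 a=(n+1,\ldots,n+1)\qquad\text{and}\qquad a=(2,2n,\ldots,2n).
\end{align}
Here $\Vv_a$ has a standard Calabi--Yau compactification $\Yv_a$, which is respectively a hypersurface of degree $n+1$ in $\mathbb P^n$ and a double cover of $\mathbb P^{n-1}$. We ask whether there are others.

\subsection{Moduli of $A_\infty$-structures}

The Yoneda algebra $A$ of a suitable basis of vanishing cycles in $\Vv_a$ is a trivial extension algebra. Lekili and Ueda \cite{LU} identified the moduli space of minimal $A_\infty$-structures on such algebras with an affine space $U$ parametrizing possibly singular Calabi--Yau stacks $Y_u$. Their theorem is recalled in Section \ref{sc:sing}. We will see that it applies when $g(a)\ge1$ and
\begin{equation}\label{eq:star}
 \parbox{0.8\textwidth}{whenever $i\ne j$ and $\gcd(a_i,a_j)>1$, there is an index $l\ne i,j$ such that $a_l$ divides $\lcm(a_i,a_j)$.}
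\end{equation}
For $n\ge3$, this holds if the exponents are all equal, if they are pairwise coprime, and in the cases \eqref{eq:two}.

In the cases \eqref{eq:two}, the space $U$ is a plane, and $Y_{(s,t)}$ is a finite quotient of the weighted projective hypersurface defined respectively by
\begin{align}
 &x_1^{n+1}+\cdots+x_n^{n+1}+s\,x_0x_1\cdots x_n+t\,x_0^{n+1},\label{eq:dwork}\\
 &x_1^2+x_2^{2n}+\cdots+x_n^{2n}+s\,(x_0x_2\cdots x_n)^2+t\,x_0^{2n}.\label{eq:double}
\end{align}
The Fukaya category of $\Vv_a$ is the point $(1,0)$. A Calabi--Yau manifold containing $\Vv_a$ deforms it to a point with values in the Novikov field $\Lambda$ over $\bC$. The difficulty is that nothing is known about holomorphic curves in the complement of $\Vv_a$, so that this point might not move at all.

\subsection{New results}

By a \emph{Calabi--Yau pair} $(M,D)$ we mean a closed connected symplectic manifold with $c_1(M)=0$, together with a divisor for which the relative Fukaya category of \cite{PS} is defined. An example is a projective Calabi--Yau manifold with a simple normal crossing divisor whose components are ample. We write $\cF(M,D)$ for the resulting split-closed derived Fukaya category over $\Lambda$; the properties that we use are listed in Section \ref{sc:fukaya}. We say that $(M,D)$ \emph{contains} a Liouville manifold of the same dimension if a Liouville domain with that completion embeds symplectically in $M\setminus D$.

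Following \cite{Or}, a dg category is \emph{geometric} if it is an admissible subcategory of the derived category of a smooth projective variety. It is \emph{connected} if its $\HH^0$ is the ground field.

\begin{definition}
A Calabi--Yau pair $(M,D)$ of real dimension $2d$ \emph{has a mirror} if $\cF(M,D)$ admits a full and faithful functor to a connected geometric Calabi--Yau category of dimension $d$ over $\Lambda$.
\end{definition}

This is a weak form of homological mirror symmetry for $M$. The mirror is not specified. It may be a variety, an orbifold, or a variety with a Brauer class, and the functor need not be an equivalence.

\begin{thm}\label{th:unique}
Let $n\ge4$, let $a$ be one of \eqref{eq:two}, and let $(M,D)$ be a Calabi--Yau pair containing $\Vv_a$. Then the vanishing cycles split-generate a subcategory of $\cF(M,D)$ equivalent to $\perf Y_u$ for some $u\in U(\Lambda)$, and exactly one of the following holds:
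\begin{enumerate}
 \item $Y_u$ is smooth.
 \item $Y_u\cong Y_{(1,0)}\otimes\Lambda$, and $(M,D)$ has no mirror.
\end{enumerate}
If $(M,D)$ has a mirror, then the vanishing cycles split-generate the whole Fukaya category, and one has
\begin{align}\label{eq:unique}
 \cF(M,D)\simeq\coh Y_u,\qquad \dim\HH^i(\cF(M,D))=b_i(\Yv_a)\ \text{ for all } i.
\end{align}
\end{thm}

In the last case, $M$ has the Betti numbers of $\Yv_a$ as soon as the closed-open map is an isomorphism. By \cite{Gan}, this follows from \eqref{eq:unique} and the standard properties of open-closed maps. Thus a Calabi--Yau threefold with a mirror which contains the affine quintic is, Floer-theoretically, a quintic.

\begin{thm}\label{th:genus}
Let $n\ge4$, and let $(M,D)$ be a Calabi--Yau pair with a mirror. If it contains pairwise disjoint Milnor fibers $\Vv_{a^{(1)}},\ldots,\Vv_{a^{(r)}}$ whose exponents satisfy \eqref{eq:star}, then
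\begin{align}
 g(a^{(1)})+\cdots+g(a^{(r)})\le1.
\end{align}
\end{thm}

\begin{cor}\label{cr:mult}
Let $f$ be any isolated hypersurface singularity in $n\ge4$ variables. If its Milnor fiber is contained in a Calabi--Yau pair with a mirror, then the multiplicity of $f$ is at most $n+1$. If it is $n+1$, then \eqref{eq:unique} holds with $a=(n+1,\ldots,n+1)$.
\end{cor}

The multiplicity $n+1$ occurs in the hypersurface of degree $n+1$, for which homological mirror symmetry is proved in \cite{Sh1}. We have not been able to remove the assumption that a mirror exists. In particular, we do not know whether case (2) of Theorem \ref{th:unique} ever occurs.

The algebraic input is the following.

\begin{thm}\label{th:realize}
Let $n\ge3$, and let $A$ and $U$ be as in Theorem \ref{th:LU} below. Let $E$ be an object with Yoneda algebra $A$ in a geometric Calabi--Yau category $\cC$ of dimension $n-1$, and let $u\in U$ classify its $A_\infty$-structure.
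\begin{enumerate}
 \item The stack $Y_u$ has canonical singularities.
 \item If $Y_u$ is smooth and $\cC$ is connected, then $E$ split-generates $\cC$ and $\cC\simeq\coh Y_u$.
\end{enumerate}
Conversely, if $n=3$, then every $u$ such that $Y_u$ has canonical singularities comes from such an object.
\end{thm}

For the exceptional unimodal singularities, this singles out the K3 surfaces inside the compactified moduli spaces of \cite[Section 1.6]{LU} in categorical terms.

\subsection{The relation with earlier work}

The idea of treating the Fukaya category of a closed manifold as a deformation of an exact one is due to Seidel \cite{Se}. The remark that $\Yv_a$ defines a Novikov-valued point of the moduli space is made in \cite[Section 1.5]{LU}. Mirror symmetry for more general Milnor fibers is studied in \cite{Gam}.

When the Liouville domain is the complement of a divisor, the deformation can be controlled through the geometry of the divisor; see \cite{Sh2,BSV}, and \cite{Mc} for birational Calabi--Yau manifolds. In our theorems, $\Vv_a$ may be a small part of $M\setminus D$. The existence of a mirror takes the place of information about its complement.

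Theorem \ref{th:realize}(1) is an analog of the theorem of Stafford and Van den Bergh \cite{SV} that a non-commutative crepant resolution forces rational singularities. Its proof uses the principle, going back to Mumford \cite{Mum} and Mukai \cite{Muk}, that a family of cycles or sheaves produces differential forms on its base. Lemma \ref{lm:boundary} is the argument of Bloch and Srinivas \cite{BS}.

\subsection{}

The paper is organized as follows. Section \ref{sc:sing} recalls the moduli space and studies its members for Brieskorn--Pham singularities. In Section \ref{sc:forms}, we construct volume forms from functors to geometric Calabi--Yau categories, and in Section \ref{sc:realize} we prove Theorem \ref{th:realize}. Section \ref{sc:fukaya} attaches a point of the moduli space to a Calabi--Yau pair. The symplectic results are proved in Section \ref{sc:proofs}.

The ground field $\bfk$ is algebraically closed of characteristic zero; in the last two sections it is $\bC$ or $\Lambda$. We write $\perf$, $\coh$ and $\Qcoh$ for the dg categories of perfect, bounded coherent and quasi-coherent complexes. All functors are derived dg functors.

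\section{Weighted hypersurface singularities}\label{sc:sing}

\subsection{The moduli space}

Let $n\ge3$, and let $\w\in\bfk[x_1,\ldots,x_n]$ be weighted homogeneous of weight $(d_1,\ldots,d_n;h)$ with an isolated critical point at the origin. Assume that
\begin{align}
 d_0=h-d_1-\cdots-d_n>0.
\end{align}
Let $\Gamma\subset\Gm^n$ be a group which contains $\{(\lambda^{d_1},\ldots,\lambda^{d_n})\}$ with finite index, and for which $\w$ is homogeneous. Write $\chi_i$ and $\chi$ for the degrees of $x_i$ and $\w$ in the character group of $\Gamma$. Introduce a variable $x_0$ of degree $\chi_0=\chi-\chi_1-\cdots-\chi_n$.

Fix a monomial basis of the Jacobi algebra of $\w$. Let $U$ be the vector space spanned by the monomials $x_0^km$ of degree $\chi$ with $k\ge1$ and $m$ in this basis. For $u\in U$, set $\W_u=\w+u$ and
\begin{align}
 Y_u=[(\W_u^{-1}(0)\setminus0)/\Gamma]\ \subset\ P=[(\bA^{n+1}\setminus0)/\Gamma].
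\end{align}
The Deligne--Mumford stack $P$ is smooth and proper, and $Y_u$ has trivial dualizing sheaf by adjunction.

The singular locus of the cone $\W_u^{-1}(0)$ meets $\{x_0=0\}$ only at the origin, so it has dimension at most one. Hence the cone is normal and irreducible, and so is $Y_u$. The locus $x_0\cdots x_n\ne0$ is a dense open subscheme of $Y_u$, since $\Gamma$ acts freely there.

The Hochschild cohomology of $Y_u$ is a direct sum over $\gamma\in\ker\chi$; see \cite{BFK} and \cite[Theorem 3.1 and Section 3.1]{LU}. Let $N$ be the set of indices of the coordinates moved by $\gamma$, and let a subscript $\gamma$ denote restriction to the fixed locus. Since $\gamma$ has determinant one on $\bA^{n+1}$, one has $|N|\ne1$. If $(\W_u)_\gamma$ has an isolated critical point, then $\gamma$ contributes to $\HH^{2\ell+|N|}$ the part of degree $\ell\chi$ of
\begin{align}\label{eq:sector}
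 \Jac((\W_u)_\gamma)\otimes\bigwedge_{i\in N}x_i^\vee,
\end{align}
where $x_i^\vee$ has degree $-\chi_i$. If $u=0$ and $\gamma$ fixes $x_0$, then the same holds with $\Jac(\w_\gamma)[x_0]$ as the first factor, and there is a second copy, multiplied by $x_0^\vee$, in one degree higher.

The pair $(\w,\Gamma)$ \emph{has no twisted deformations} if no $\gamma\ne1$ contributes to $\HH^2(Y_0)$ a monomial with a positive exponent of $x_0$. Here $x_0^\vee$ counts as $x_0^{-1}$.

\begin{thm}[{\cite[Theorems 1.6 and 4.1]{LU}}]\label{th:LU}
Assume that $(\w,\Gamma)$ has no twisted deformations, and that the category of $\Gamma$-equivariant matrix factorizations of $\w$ has a tilting object with endomorphism algebra $A^0$. Let $A=A^0\oplus(A^0)^\vee[1-n]$ be the trivial extension algebra. Then there is a family $(\cA_u)_{u\in U}$ of minimal $A_\infty$-structures on $A$ with the following properties:
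\begin{enumerate}
 \item For a point $u$ with values in a field, $\cA_u$ is the minimal model of the endomorphism algebra of a split-generator of $\perf Y_u$.
 \item For a commutative $\bfk$-algebra $R$, every minimal $R$-linear $A_\infty$-structure on $A\otimes R$ is gauge equivalent to $\cA_u$ for a unique $u\in U(R)$.
\end{enumerate}
\end{thm}

\subsection{Brieskorn--Pham singularities}

Let $\w=x_1^{a_1}+\cdots+x_n^{a_n}$, where $a_n$ is the largest exponent, and let
\begin{align}
 \Gamma=\{(\lambda_1,\ldots,\lambda_n)\in\Gm^n\mid\lambda_1^{a_1}=\cdots=\lambda_n^{a_n}\}.
\end{align}
One has $h=\lcm(a_1,\ldots,a_n)$ and $d_i=h/a_i$, so that
\begin{align}\label{eq:genus}
 g(a)\ge1\iff d_0>0,\qquad g(a)\ge2\iff d_0>d_n.
\end{align}
We assume $g(a)\ge1$. By \cite{FU}, there is a tilting object for which $A^0$ is the tensor product of the path algebras of the Dynkin quivers of types $A_{a_1-1},\ldots,A_{a_n-1}$.

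The character group of $\Gamma$ modulo $\chi$ is $\bigoplus_i\bZ/a_i\bZ$, and $\chi_0$ is $(-1,\ldots,-1)$ in it. Therefore
\begin{align}\label{eq:congruence}
 \deg(x_0^{e_0}\cdots x_n^{e_n})\in\bZ\chi\iff e_i\equiv e_0 \bmod a_i\ \text{ for } i=1,\ldots,n.
\end{align}

\begin{lemma}\label{lm:twisted}
If $a$ satisfies \eqref{eq:star}, then $(\w,\Gamma)$ has no twisted deformations.
\end{lemma}

\begin{proof}
Suppose that $\gamma\ne1$ contributes to $\HH^2(Y_0)$ a monomial of degree $\ell\chi$ with exponents $(e_0,\ldots,e_n)$ and $e_0>0$. Then $\gamma$ fixes $x_0$. For $i\ge1$, one has $e_i=-1$ if $i\in N$, and $0\le e_i\le a_i-2$ otherwise.

Since $\ell h=\sum e_id_i>-(d_1+\cdots+d_n)>-h$, one has $\ell\ge0$. The cohomological degree is at least $2\ell+|N|$, so $N=\{i,j\}$ has two elements. The eigenvalues of $\gamma$ on $x_i$ and $x_j$ are inverse to each other, which gives $\gcd(a_i,a_j)>1$. By \eqref{eq:congruence}, the integer $e_0+1$ is divisible by $a_i$ and $a_j$, and by no $a_l$ with $l\ne i,j$. This contradicts \eqref{eq:star}.
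\end{proof}

\begin{lemma}\label{lm:noncanonical}
If $x_0$ and $x_n$ have the same exponent in every monomial occurring in $u$, then $Y_u$ has a non-canonical singularity. If $g(a)\ge2$, then this is the case for all $u\in U$.
\end{lemma}

\begin{proof}
The hypersurface $F=\W_u(1,x_1,\ldots,x_n)=0$ is an \'etale chart of $Y_u$. Give $x_i$ the weight $d_i$ for $i<n$, and give $x_n$ the weight $d_n+d_0$. By assumption, every monomial of $F$ has weight at least $h$, which is the sum of the weights of the variables. On the other hand, if $F=0$ were canonical at the origin, then for any positive weights some monomial of $F$ would have weight less than their sum \cite[Theorem 4.6]{Re}. This proves the first statement.

Assume $g(a)\ge2$, and let $x_0^{e_0}\cdots x_n^{e_n}$ be a monomial in $U$. Then $e_0d_0\le h=a_nd_n$, and \eqref{eq:genus} gives $e_0<a_n$. Since $0\le e_n<a_n$, it follows from \eqref{eq:congruence} that $e_n=e_0$.
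\end{proof}

\subsection{The two pencils}

Let $a$ be one of \eqref{eq:two}. Then $d_0=1$, and \eqref{eq:congruence} shows that $\W_{(s,t)}$ is given by \eqref{eq:dwork} or \eqref{eq:double}. Set $a_0=h$, so that $a_0\chi_0=\chi$. Set $c=n+1$ in the first case and $c=n$ in the second.

\begin{lemma}\label{lm:smooth}
If $t\ne0$ and $c^ct\ne(-s)^c$, then $Y_{(s,t)}$ is smooth, and $\dim\HH^i(Y_{(s,t)})=b_i(\Yv_a)$ for all $i$.
\end{lemma}

\begin{proof}
Let $m$ be the monomial with coefficient $s$, which involves $c$ variables. At a critical point of $\W_{(s,t)}$, one has $ctx_0^h=-sm$, and $cx_i^h=-sm$ for the other variables in $m$. In the second case one also has $x_1=0$. If $m=0$, then the point is the origin. If $m\ne0$, then the product of these $c$ equations gives $c^ct=(-s)^c$. This proves smoothness.

The restriction of $\W_{(s,t)}$ to each fixed locus now has an isolated critical point. By the Koszul resolution, the graded dimension of its Jacobi algebra depends only on the degrees of the variables. So \eqref{eq:sector} is counted by exponents with $e_i=-1$ for $i\in N$ and $0\le e_i\le a_i-2$ for $i\notin N$, subject to \eqref{eq:congruence}.

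If $e_0\ge0$, then every $i$ with $a_i=h$ lies outside $N$. Hence $|N|\le1$, and so $\gamma=1$. The solutions are $1,m,\ldots,m^{n-1}$, which give one class in each of the degrees $0,2,\ldots,2n-2$.

If $e_0=-1$, then all $e_i$ are $-1$, and one obtains a class of degree $n-1$ for each $\gamma$ which moves every coordinate. These $\gamma$ are the tuples $(\lambda_0,\ldots,\lambda_n)$ with $\lambda_i^{a_i}=1$, $\lambda_i\ne1$ and $\prod\lambda_i=1$. The same tuples index the usual basis of the primitive cohomology of the Fermat hypersurface $\Yv_a$.
\end{proof}

\section{Volume forms via Hochschild homology}\label{sc:forms}

We grade Hochschild homology so that an object $E$ of $\cC$ has a canonical map $\tau_E\colon\Hom^i(E,E)\to\HH_{-i}(\cC)$. These maps are natural with respect to functors. For a smooth projective variety $T$ one has $\HH_i(T)\cong\bigoplus_qH^q(T,\Omega_T^{q+i})$. In particular,
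\begin{align}\label{eq:HKR}
 \HH_{-d}(T)\cong
 \begin{cases}H^d(T,\cO_T)&\dim T=d,\\0&\dim T<d.\end{cases}
\end{align}

A proper dg category $\cC$ is \emph{Calabi--Yau of dimension $d$} if there is a linear map $\tr\colon\HH_{-d}(\cC)\to\bfk$ such that composition followed by $\tr\circ\,\tau_E$ gives perfect pairings
\begin{align}
 \Hom^i(F,E)\otimes\Hom^{d-i}(E,F)\to\bfk.
\end{align}
Equivalently, the Serre bimodule is isomorphic to the $d$-th shift of the diagonal. It follows that $\HH_{-d}(\cC)^\vee\cong\HH^0(\cC)$.

In this section, $Y$ is a normal integral closed substack of dimension $d$ of a stack $P$ as in Section \ref{sc:sing}, and we assume that it contains a dense open subscheme. Choose a smooth dense affine open subscheme $Y^\circ\subset Y$ and a smooth projective compactification $T$ of $Y^\circ$. For a closed point $y\in Y^\circ$, the sheaf $\cO_y$ is an object of both $\perf Y$ and $\coh T$.

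\begin{prop}\label{pr:extension}
Let $\Phi\colon\perf Y\to\cC$ be a full and faithful functor to a geometric Calabi--Yau category of dimension $d$. Then there is a functor $\Psi\colon\coh T\to\cC$ such that $\Psi(\cO_y)\simeq\Phi(\cO_y)$ for all $y\in Y^\circ$, and
\begin{align}
 \Psi_*\colon\HH_{-d}(T)\to\HH_{-d}(\cC)
\end{align}
is non-zero.
\end{prop}

\begin{proof}
Let $\iota\colon\cC\to\coh X$ be an admissible embedding with $X$ smooth and projective, and let $\iota^!$ be its right adjoint. By \cite[Theorem 1.2]{BFN}, the functor $\iota\Phi$ is the integral transform with a kernel $K\in\Qcoh(Y\times X)$.

We first show that $K$ is bounded and coherent. Let $j\colon Y\to P$ be the inclusion, and set $G=\iota\Phi j^*$. The kernel of $G$ is $(j\times\id)_*K$, and it is also the image of $\Delta_*\cO_P$ under $\id\otimes G$. Since $P$ is smooth with finite diagonal, $\Delta_*\cO_P$ is perfect, and hence is split-generated by external products of perfect complexes \cite{BFN}. As $G$ preserves perfect complexes, $(j\times\id)_*K$ is perfect. Therefore $K\in\coh(Y\times X)$.

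A bounded coherent complex on an open subscheme of a noetherian scheme extends to the whole scheme. Choose $\overline K\in\coh(T\times X)$ extending $K|_{Y^\circ\times X}$. Let $\Psi$ be the integral transform with kernel $\overline K$ followed by $\iota^!$. The restriction of an integral transform to complexes with finite support in $Y^\circ$ depends only on the restriction of the kernel to $Y^\circ\times X$. Since $\iota^!\iota\simeq\id$, the functors $\Psi$ and $\Phi$ agree on these complexes.

Let $y\in Y^\circ$ and $E=\Psi(\cO_y)$. Since $\Phi$ is full and faithful, $\Psi$ sends a generator $\xi$ of the line $\Ext^d(\cO_y,\cO_y)$ to a generator of $\Hom^d(E,E)$. The functional $\tr\circ\,\tau_E$ is non-zero on this space, because it is the pairing with $\id_E$. Hence
\begin{align}
 \tr\bigl(\Psi_*\tau_{\cO_y}(\xi)\bigr)=\tr\bigl(\tau_E(\Psi\xi)\bigr)\ne0,
\end{align}
which proves the proposition.
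\end{proof}

\begin{cor}\label{cr:canonical}
In the situation of Proposition \ref{pr:extension}, assume that $\omega_Y\cong\cO_Y$. Then $Y$ has canonical singularities.
\end{cor}

\begin{proof}
By Proposition \ref{pr:extension}, \eqref{eq:HKR} and Serre duality, there is a non-zero $\sigma\in H^0(T,\omega_T)$. A rational map from a smooth variety to $T$ is defined in codimension one, so the pull-back of $\sigma$ along it is regular.

Applying this to \'etale charts of the smooth locus of $Y$, we see that $\sigma$ is regular there. By normality it is a global section of $\omega_Y\cong\cO_Y$. As $Y$ is proper and integral, $\sigma$ generates $\omega_Y$. Applying the same remark to a resolution of an \'etale chart of $Y$, we see that this generator has no poles on the resolution.
\end{proof}

Next we show that the images of two such functors cannot be orthogonal.

\begin{lemma}\label{lm:boundary}
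Let $T_1$ and $T_2$ be smooth projective varieties of dimension $d$. If $Q\in\coh(T_2\times T_1)$ vanishes on a product of dense open subsets, then its integral transform is zero on $\HH_{-d}(T_2)$.
\end{lemma}

\begin{proof}
The map on Hochschild homology depends additively on the class of $Q$ in the Grothendieck group. An irreducible subvariety of the support of $Q$ fails to dominate one of the two factors. So it has a resolution $p=(p_2,p_1)\colon Z\to T_2\times T_1$ such that $p_1$ or $p_2$ factors through a smooth projective variety $B$ of dimension less than $d$. By induction on the dimension of the support, $[Q]$ is an integral combination of the classes $[p_*\cO_Z]$. The functor $p_{1*}p_2^*$ factors through $\coh B$, and $\HH_{-d}(B)=0$ by \eqref{eq:HKR}.
\end{proof}

\begin{prop}\label{pr:meet}
Let $\Phi_i\colon\perf Y_i\to\cC$ for $i=1,2$ be two functors as in Proposition \ref{pr:extension}. If $\cC$ is connected, then there are points $y_i\in Y_i^\circ$ such that
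\begin{align}
 \Hom^*(\Phi_1(\cO_{y_1}),\Phi_2(\cO_{y_2}))\ne0.
\end{align}
\end{prop}

\begin{proof}
We use two standard facts. First, a functor $\Psi$ between smooth and proper dg categories has a right adjoint $\Psi^!$. The maps $\Psi_*$ and $\Psi^!_*$ are adjoint for the Mukai pairing, which is a perfect pairing between $\HH_i$ and $\HH_{-i}$ \cite{CW,Po,Shk}. Second, for smooth complex projective varieties, the action of an integral transform on Hochschild homology is identified with its action on singular cohomology \cite{MS}. The latter commutes with complex conjugation, so the ranks on $\HH_d$ and $\HH_{-d}$ are equal. By the Lefschetz principle, this equality also holds over $\bfk$.

Since $\cC$ is connected, $\HH_{-d}(\cC)$ is a line, and hence so is $\HH_d(\cC)$. Let $\Psi_i\colon\coh T_i\to\cC$ be given by Proposition \ref{pr:extension}. Both $\Psi_{i*}$ are surjective on $\HH_{-d}$. The map $\iota_*$ is injective, so the second fact, applied to $\iota\Psi_1$, shows that $\Psi_{1*}$ is surjective on $\HH_d$. By the first fact, $\Psi^!_{1*}$ is then injective on $\HH_{-d}(\cC)$. It follows that $\Psi_1^!\Psi_2$ is non-zero on $\HH_{-d}(T_2)$.

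If the conclusion fails, then $\Hom^*(\cO_{y_1},\Psi_1^!\Psi_2(\cO_{y_2}))=0$ for all $y_i\in Y_i^\circ$. So the kernel of $\Psi_1^!\Psi_2$ vanishes on $Y_2^\circ\times Y_1^\circ$, which contradicts Lemma \ref{lm:boundary}.
\end{proof}

\section{Realizable $A_\infty$-structures}\label{sc:realize}

\begin{proof}[Proof of Theorem \ref{th:realize}]
By Theorem \ref{th:LU}, the subcategory of $\cC$ split-generated by $E$ is equivalent to $\perf Y_u$. Statement (1) follows from Corollary \ref{cr:canonical}.

If $Y_u$ is smooth, then this subcategory is smooth and proper, and hence admissible. As in \cite{Br}, the Calabi--Yau property makes the resulting semiorthogonal decomposition orthogonal. The projection to $\perf Y_u$ is then a non-zero idempotent of $\HH^0(\cC)=\bfk$. So it is the identity, which proves (2).

Finally, let $n=3$, and assume that $Y_u$ is canonical. Its minimal resolution $\widetilde Y_u$ is a smooth proper Deligne--Mumford stack with trivial canonical bundle. The pull-back $\perf Y_u\to\coh\widetilde Y_u$ is full and faithful, since the singularities are rational. The category $\coh\widetilde Y_u$ is Calabi--Yau of dimension two, and it is geometric by \cite{BLS}.
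\end{proof}

\section{Deformations of the Fukaya category of the Milnor fiber}\label{sc:fukaya}

Let $(M,D)$ be a Calabi--Yau pair of real dimension $2d$, where $d=n-1\ge3$. Let $R$ be the power series ring over $\bC$ with one variable for each component of $D$, and let $\m$ be its maximal ideal. We use the following properties of the relative Fukaya category \cite{PS,Se}:
\begin{itemize}
 \item It is a $\bZ$-graded curved $A_\infty$-category over $R$ whose morphism spaces are free of finite rank.
 \item Its reduction modulo $\m$ is the Fukaya category of compact exact Lagrangian branes in $M\setminus D$.
\end{itemize}
Branes equipped with bounding cochains form an uncurved category. The symplectic class determines a continuous homomorphism $R\to\Lambda$ sending $\m$ to elements of positive valuation. The category $\cF(M,D)$ is obtained by extending scalars along it and adding cones and direct summands.

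By \cite{FU} and \cite[Section 1.4]{LU}, there is a basis $(S_i)$ of graded vanishing cycles in $\Vv_a$ such that the Yoneda algebra of $S=\bigoplus S_i$ is the algebra $A$ of Section \ref{sc:sing}. Assume that $g(a)\ge1$ and that \eqref{eq:star} holds. Then Theorem \ref{th:LU} applies by Lemma \ref{lm:twisted}, and the Floer algebra of $S$ in $\Vv_a$ is classified by a point $u_0\in U(\bC)$.

\begin{prop}\label{pr:point}
If $(M,D)$ contains $\Vv_a$, then the spheres $S_i$ admit bounding cochains. They split-generate a subcategory of $\cF(M,D)$ equivalent to $\perf Y_u$, where $u\in U(\Lambda)$ and all coordinates of $u-u_0$ have positive valuation.
\end{prop}

\begin{proof}
Since $\Vv_a$ is simply connected, the embedding is exact and compatible with the gradings. The integrated maximum principle \cite[Lemma 7.2]{AS} shows that the Fukaya category of $\Vv_a$ is a full subcategory of that of $M\setminus D$.

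The obstructions to constructing a bounding cochain on $S_i$ order by order lie in $H^2(S_i;\bC)\otimes\m^k/\m^{k+1}$. They vanish because $d\ge3$. So the endomorphisms of $S$ form an uncurved $A_\infty$-algebra over $R$, whose reduction modulo $\m$ is quasi-isomorphic to $\cA_{u_0}$.

Choose a contraction of the reduced complex onto its cohomology $A$, and apply the perturbation lemma, which converges $\m$-adically. The induced differential on $A\otimes R$ vanishes, since $A$ lives in degrees $0$ and $d$. Homotopy transfer therefore gives a minimal $A_\infty$-structure on the graded module $A\otimes R$ which reduces to $\cA_{u_0}$.

We claim that its product is a trivial deformation of the graded algebra $A$. The path algebra of a tree has no Hochschild cohomology in positive degrees, so the same is true of $A^0$ by the K\"unneth formula. The part of degree zero is a deformation of $A^0$, and it is trivial since $\HH^2(A^0)=0$. The part of degree $d$ is then a deformation of the bimodule $(A^0)^\vee$. It is trivial since linear duality gives
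\begin{align}
 \Ext^1_{A^0\text{-}A^0}\bigl((A^0)^\vee,(A^0)^\vee\bigr)\cong\HH^1(A^0)=0.
\end{align}
Products of two elements of degree $d$ vanish. This proves the claim, with a trivialization which is the identity modulo $\m$.

Theorem \ref{th:LU}(2) now gives a point of $U(R)$ which reduces to $u_0$. Its image $u\in U(\Lambda)$ has the required properties by Theorem \ref{th:LU}(1).
\end{proof}

\section{Calabi--Yau compactifications of Milnor fibers}\label{sc:proofs}

\begin{proof}[Proof of Theorem \ref{th:unique}]
By \cite[Theorem 1.7 and Section 8]{LU}, one may take $u_0=(1,0)$. Let $u=(s,t)$ be given by Proposition \ref{pr:point}. Then $s$ has valuation zero, and $t$ is zero or has positive valuation. In particular, $c^ct\ne(-s)^c$.

If $t\ne0$, then $Y_u$ is smooth by Lemma \ref{lm:smooth}. If $t=0$, then rescaling $x_0$ identifies $Y_u$ with $Y_{(1,0)}\otimes\Lambda$. This stack has a non-canonical singularity by Lemma \ref{lm:noncanonical}. So $\perf Y_u$ does not embed in any geometric Calabi--Yau category of dimension $n-1$ by Corollary \ref{cr:canonical}, and $(M,D)$ has no mirror.

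Suppose now that $\cF(M,D)\to\cC$ is a mirror. Then $Y_u$ is smooth, and the composition of the full and faithful functors
\begin{align}
 \coh Y_u\to\cF(M,D)\to\cC
\end{align}
is an equivalence by Theorem \ref{th:realize}(2). Hence both functors are equivalences. The Hochschild cohomology is given by Lemma \ref{lm:smooth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:genus}]
Let $\cF(M,D)\to\cC$ be a mirror, and discard the Milnor fibers of genus zero. By Proposition \ref{pr:point}, each remaining one gives a full and faithful functor $\Phi_i\colon\perf Y_{u_i}\to\cC$, whose image is split-generated by its vanishing cycles.

The stack $Y_{u_i}$ has canonical singularities by Corollary \ref{cr:canonical}, so $g(a^{(i)})=1$ by Lemma \ref{lm:noncanonical}. Vanishing cycles in disjoint Milnor fibers have no Floer cohomology between them. If two Milnor fibers remained, then the images of the corresponding functors would be orthogonal, which contradicts Proposition \ref{pr:meet}.
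\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:mult}]
Let $k\ge2$ be at most the multiplicity of $f$. We recall why the Milnor fiber of $f$ contains $\Vv_{(k,\ldots,k)}$; compare \cite{Ke}. For a general small $\delta$, the lowest order term $F_k$ of
\begin{align}
 F=f+\delta(x_1^k+\cdots+x_n^k)
\end{align}
has an isolated critical point. For a general small $\varepsilon>0$, the intersection of $F^{-1}(\varepsilon^k)$ with a Milnor ball of $f$ is Liouville deformation equivalent to the Milnor fiber of $f$. As $\varepsilon\to0$, the functions $\varepsilon^{-k}F(\varepsilon x)$ converge to $F_k$ on any fixed ball $B$. So this intersection contains a Liouville subdomain deformation equivalent to $F_k^{-1}(1)\cap B$ with $B$ large. The completion of this subdomain is $\Vv_{(k,\ldots,k)}$, since the forms of degree $k$ with an isolated critical point form a connected set. Finally, the negative Liouville flow carries a rescaled copy of it into any given Liouville domain whose completion is the Milnor fiber of $f$.

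If the multiplicity is at least $n+2$, take $k=n+2$. Then $g(k,\ldots,k)=n+1>1$, which contradicts Theorem \ref{th:genus}. If the multiplicity is $n+1$, take $k=n+1$ and apply Theorem \ref{th:unique}.
\end{proof}

\end{document}
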